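# Strong convergence for irregular random graphs and randomly permuted matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong convergence for configuration models with finitely many vertex types. The limit is the Bernoulli graphing of the local limit. We also prove a norm bound for polynomials in random permutations and arbitrary deterministic matrices with bounded absolute row and column sums. These results give Friedman's theorem for every degree sequence and a permutation analogue of the Collins–Male theorem. They settle both conjectures of Dogon and Maor, two questions of Jardón-Sánchez and Tóth, and a problem left open by Alev and Rao. The proof uses neither high traces nor the polynomial method. An interpolation bounds the number of outlying eigenvalues, and a noise-stability argument then rules them out.

## 1. Introduction

### 1.1 Previous results

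Friedman [F] proved that the nontrivial eigenvalues of a random $d$-regular graph are at most $2\sqrt{d-1}+o(1)$ in absolute value. Bordenave and Collins [BC] proved that independent random permutation matrices converge *strongly*: on $\mathbf 1^\perp$, the norm of every polynomial in them converges to its free value. The polynomial method [CGTV] gives another proof. Dogon and Maor [DM] and Alev and Rao [AR] applied this theorem to zig-zag products and related constructions. Bowen [Bo] extended it to a regular block model, where the limit includes a Koopman representation.

In all of these results the operator is a polynomial in permutations with constant matrix coefficients. Its lift to the universal cover is therefore one fixed periodic operator. Two basic problems lie outside this setting.

**Irregular graphs.** Jardón-Sánchez and Tóth [JT, §6] asked whether configuration graphs with a fixed degree distribution are almost Ramanujan. They also asked the weaker question of whether the Bernoulli graphing of a unimodular Galton–Watson tree is Ramanujan. Put
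$$\rho_\delta=\frac{2\sqrt{\delta-1}}{\delta}.$$
For bounded degrees with a limiting law of minimum $\delta$, Dogon and Maor showed that the second normalized eigenvalue is at least $\rho_\delta-o(1)$. They conjectured a matching upper bound when all degrees are at least $\delta\ge3$ [DM, Conjecture 4.6].

**Deterministic matrices.** Collins and Male [CM] proved that Haar unitaries are strongly asymptotically free from deterministic matrices. For permutations, the general result is weak convergence, namely freeness over the diagonal [ACDGM]. There are also eigenvalue bounds for particular non-normal models [BQZ]. Alev and Rao proved weak convergence for randomly relabelled graphs of large girth and left strong convergence open. The zig-zag conjecture [DM, Conjecture 3.15] is another instance of this problem.

### 1.2 New results

The general results are Theorems 4 and 5 in Section 2. We first state their main consequences.

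Let $\mathsf A$ be the adjacency matrix of the configuration model with degrees $d_1,\dots,d_n\ge1$, where a loop counts twice. Put $N=\sum_v d_v$ and $\mathsf D=\operatorname{diag}(d_v)$. Let $\omega_1\ge\dots\ge\omega_n$ be the eigenvalues of $\mathsf D^{-1/2}\mathsf A\mathsf D^{-1/2}$.

**Theorem 1 (Friedman's theorem for every degree sequence).** *Fix $\theta\in(0,1]$ and $\varepsilon>0$. With probability tending to one as $N\to\infty$, uniformly over all degree sequences,*
$$|\langle f,\mathsf Af\rangle|\le\sum_v\big(\theta(d_v-1)+\theta^{-1}+\varepsilon d_v\big)|f_v|^2\qquad\text{whenever }\sum_vd_vf_v=0.\tag{1}$$
*In particular, if all degrees are at least a fixed $\delta\ge2$, then $\max_{i\ge2}|\omega_i|\le\rho_\delta+\varepsilon$ with probability tending to one. If also $\Omega(N)$ vertices have degree exactly $\delta$, then $\omega_2\to\rho_\delta$ and $\omega_n\to-\rho_\delta$ in probability.*

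There is no upper bound or moment condition on the degrees.

Next let $A=A^{(n)}$ be a tuple of deterministic $n\times n$ matrices. Let $a$ be a tuple generating a unital $C^*$-algebra with a faithful tracial state $\tau$. Call $A$ *homogeneous with limit $a$* if the following hold.

- **(H1)** The absolute row and column sums are bounded uniformly in $n$, and $\mathbf 1$ is an eigenvector of each matrix and of its adjoint.
- **(H2)** For every $*$-polynomial $q$, we have $\|q(A)|_{\mathbf 1^\perp}\|\to\|q(a)\|$ and $\max_x|q(A)_{xx}-\tau(q(a))|\to0$.

Examples are long cycles, tori, and regular two-sided near-Ramanujan graphs of growing girth. Some condition on diagonals is needed, because permutations are in general free only over the diagonal.

**Theorem 2 (strong asymptotic freeness).** *Let $Z_1,\dots,Z_r$ be independent, each of one of the following kinds:*

1. *$UAU^*$, where $U$ is a uniform permutation matrix and $A$ is homogeneous with a given limit;*
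2. *a uniform permutation matrix, with limit a Haar unitary;*
3. *a uniform perfect matching ($n$ even), with limit a self-adjoint unitary of trace zero.*

*Let $z_1,\dots,z_r$ be the limits, placed in their reduced free product $(\mathcal A,\tau)$. For every $*$-polynomial $P$, in probability,*
$$\|P(Z)|_{\mathbf 1^\perp}\|\to\|P(z)\|,\qquad n^{-1}\operatorname{Tr}P(Z)\to\tau(P(z)).$$

Kinds 2 and 3 recover [BC]. Kind 1 gives strong convergence in the model of [AR] whenever the graphs are near-Ramanujan, which is a necessary condition.

**Corollary 3 (zig-zag products).** *Let $\mathsf H$ be a vertex-transitive graph on $d$ vertices, good in the sense of [CCM], with threshold $\Lambda_{\mathsf H}$. Form its zig-zag product with the $d$-regular configuration model. The spectrum on $\mathbf 1^\perp$ converges in probability, in Hausdorff distance, to the spectrum of the zig-zag product of the $d$-regular tree with $\mathsf H$. In particular $\lambda_2\to\Lambda_{\mathsf H}$.*

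Our results are qualitative. We do not obtain the rates of [CGTV, Bo], and we do not address the finite-size corrections proposed in [DM].

### 1.3 Method

Section 4 compares a random matching of $2N$ points with two independent matchings of $N$ points. This is inspired by the interpolations in [GT, BGT, BBH]. It shows that the expected number of outliers is bounded.

Section 5 deduces that a smooth spectral cutoff at the outliers is stable under resampling edges. It therefore stays correlated with its conditional expectation given a subcritical set of edges. Symmetry forces that conditional expectation to be carried by local functions and short cycles, and the limit operator accounts for both.

The use of smooth test functions and linearization follows [HT].

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm. Constants $C$ may change from line to line.

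## 2. The general theorems

### 2.1 Cell models and their limits

Fix a finite set $\mathcal C$ of colours with an involution $c\mapsto\bar c$. Let $V=\bigsqcup_cV_c$ be a set of coloured *ports*. A *matching* of $V$ is a fixed-point-free involution $\sigma$ with $\sigma(V_c)=V_{\bar c}$. We write $S$ for its permutation operator. A finite $V$ is *$\alpha$-balanced* if it has a matching and $|V_c|\ge\alpha|V|$ for all $c$.

Fix finitely many *types* $t$. Each has a nonempty finite set $V^t$ of named, coloured ports and a tuple $A^t=(A^t_1,\dots,A^t_\ell)$ of matrices on $\mathbb C^{V^t}$. A *cell* is a copy of a type. A *network* is a collection of cells with a matching of all their ports.

A network carries the operator $S$ and the block-diagonal tuple $A$, both acting on $\ell^2$ of its ports. We view it as a multigraph whose vertices are cells and whose edges are matched pairs. Balls, trees and cycles refer to this multigraph.

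A *cell model* is a sequence of finite collections of cells, each with a uniformly random matching. We require that the number $N$ of ports tends to infinity, that the port sets are $\alpha$-balanced for a fixed $\alpha>0$, and that the proportion of cells of type $t$ tends to some $p_t>0$.

To define the limit, put $\nu_c=\sum_tp_t|V^t_c|$, so that $\nu_c=\nu_{\bar c}>0$. A random *branch of colour $c$* is built recursively:

- Choose a pair $(t,x)$ with $x\in V^t_c$, with probability $p_t/\nu_c$.
- Take a cell of type $t$ and give its ports independent uniform labels in $[0,1]$.
- Leave $x$ free. Match each other port, of colour $c'$ say, to the free port of an independent branch of colour $\bar c'$.

Let $Y_c$ be the probability space of such branches. Set
$$X=\bigsqcup_cY_c\times Y_{\bar c},\tag{2}$$
with weights proportional to $\nu_c$. After the two free ports are joined, a point of $X$ is a labelled tree network, rooted at the free port of the first branch. Equivalently,
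$$X=\bigsqcup_tV^t\times\Omega_t,\qquad \Omega_t=[0,1]^{V^t}\times\prod_{x\in V^t}Y_{\overline{c(x)}},\tag{3}$$
where $c(x)$ is the colour of $x$ and each $\{x\}\times\Omega_t$ has weight proportional to $p_t$.

On $L^2(X)$, let $\mathbf S$ exchange the two branches in (2), and let $\mathbf A_i=\bigoplus_tA^t_i\otimes1$ in (3). Thus $\mathbf S$ is a self-adjoint unitary. These operators act by moving the root. They are the operators of the *Bernoulli graphing* of the random tree.

**Theorem 4 (strong convergence of cell models).** *For every cell model and every $*$-polynomial $P$,*
$$\|P(A,S)\|\to\|P(\mathbf A,\mathbf S)\|\quad\text{in probability}.$$

No trivial eigenvectors are removed: every outlier, including the Perron eigenvalue, is present in the limit. By polynomial approximation, the spectrum of every self-adjoint polynomial converges in Hausdorff distance.

With one colour and one type for each degree, Theorem 4 covers the whole spectrum of the adjacency matrix and the Laplacians of bounded-degree configuration graphs. Further types and colours give vertex potentials, edge weights and multi-type graphs.

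The second theorem lets the deterministic matrices vary arbitrarily with $N$.

**Theorem 5 (comparison).** *Fix $\mathcal C,\alpha,M,\varepsilon$ and a $*$-polynomial $P$. Let $V$ be $\alpha$-balanced with $|V|=N$, and let $S$ be a uniform matching of $V$. Let $A$ be any tuple of matrices on $\mathbb C^V$ with absolute row and column sums at most $M$. Let $(\mathbf A,\mathbf S)$ be the limit operators for the single type $(V,A)$. Then*
$$\mathbb P\big(\|P(A,S)\|>\|P(\mathbf A,\mathbf S)\|+\varepsilon\big)\to0\qquad(N\to\infty),$$
*uniformly in $V$ and $A$.*

### 2.2 Reduction to pencils

In proving these two theorems we may take the $A_i$ Hermitian, by passing to real and imaginary parts. A *pencil* is
$$H=a_0\otimes1+\sum_ia_i\otimes A_i+b\otimes S,$$
with fixed Hermitian $k\times k$ coefficients. Write $\mathbf H$ for its value at $(\mathbf A,\mathbf S)$. A *test function* for the pencil is an $h\in C_c^\infty(\mathbb R)$ with $0\le h\le1$ whose support is disjoint from $\operatorname{spec}\mathbf H$.

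**Lemma 6.** *Given $P,M,\varepsilon$, there are finitely many pencils and one function $h$ with the following property. Suppose $\|A_i\|,\|\mathbf A_i\|\le M$ and $\|P(A,S)\|>\|P(\mathbf A,\mathbf S)\|+\varepsilon$. Then, for one of these pencils, $h$ is a test function and $\operatorname{Tr}h(H)\ge1$.*

*Proof.* Replace $P$ by $P^*P$ and $\varepsilon$ by $\varepsilon^2$. Self-adjoint linearization [A; BMS, §3] provides a pencil $L=\begin{pmatrix}0&u^*\\u&Q\end{pmatrix}$ such that $Q^{-1}$ has polynomial entries and $P=-u^*Q^{-1}u$. Then
$$L_\lambda:=L-\lambda E_{11}=T^*\begin{pmatrix}P-\lambda&0\\0&Q\end{pmatrix}T,\qquad T=\begin{pmatrix}1&0\\Q^{-1}u&1\end{pmatrix}.$$
The norms of $T^{-1}$ and $Q^{-1}$ are bounded in terms of $P$ and $M$. So there is $\gamma=\gamma(P,M,\varepsilon)\in(0,\varepsilon/2)$ such that $\operatorname{spec}\mathbf L_\lambda$ avoids $[-2\gamma,2\gamma]$ whenever $\lambda\ge\|P(\mathbf A,\mathbf S)\|+\varepsilon/2$.

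On the other hand, $L_\lambda(A,S)$ has an eigenvalue in $[-\gamma,\gamma]$ whenever $\lambda$ is within $\gamma$ of the eigenvalue $\|P(A,S)\|$. Let $\lambda$ range over a finite $\gamma$-net of the possible norms. Take $h=1$ on $[-\gamma,\gamma]$, with support in $[-2\gamma,2\gamma]$. ∎

Both upper bounds therefore reduce to proving $\mathbb E\operatorname{Tr}h(H)\to0$ for test functions $h$.

### 2.3 Local facts

Give the ports of a cell model independent uniform labels. A *local function* is a bounded measurable function $f$ on $X$, possibly vector-valued, that depends only on a ball of fixed radius around the root. Evaluating it at each port of the finite network gives a vector $f_N$. We set $f_N=0$ where that ball is not a tree.

We use two standard facts.

- **(L1)** For fixed $R$, the expected number of cycles of length at most $R$ is $O(1)$. With probability tending to one, every ball of radius $R$ has at most one cycle.
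- **(L2)** For local $f$, we have $N^{-1}\sum_xf_N(x)\to\int_X f$ in probability.

Fact (L1) holds because the expected number of connected subgraphs with $v$ cells and $e$ edges is $O(N^{v-e})$. Fact (L2) follows by exploring from one and from two uniform roots, as in [DM, Lemma 4.2]. The explorations collide with probability $O(1/N)$ and converge to independent samples from $X$.

Let $P$ be a polynomial, possibly with matrix coefficients, and put $\mathbf P=P(\mathbf A,\mathbf S)$. Away from short cycles, $P(A,S)f_N=(\mathbf Pf)_N$. Hence
$$N^{-1}\|P(A,S)f_N\|^2\to\|\mathbf Pf\|^2\quad\text{in probability}.\tag{4}$$
Local functions are dense in $L^2(X)$, so (4) proves the lower bound in Theorem 4.

**Lemma 7.** *Let $h$ be a test function. In probability:*

- **(a)** *$N^{-1/2}\|h(H)f_N\|\to0$ for every local $f$;*
- **(b)** *$\max_e\|h(H)e\|\to0$, where $e$ ranges over the standard basis vectors.*

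*Part (b) holds for any sequence of random networks with the same types that satisfies (L1).*

*Proof.* Part (a) follows from (4), polynomial approximation and $h(\mathbf H)=0$.

For (b), we first show that every connected network $\mathsf G$ with at most one cycle satisfies
$$\|P_{\mathsf G}\|\le\|\mathbf P\|,\tag{5}$$
where $P_{\mathsf G}$ is the value of $P$ on $\mathsf G$.

Suppose $\mathsf G$ is a tree and $v\neq0$ is finitely supported. Choose a ball, of radius $R$ say, containing all cells within distance $\deg P+1$ of the support of $v$. Call a cell of a labelled network a *centre* if its $R$-ball is a copy of this ball and it holds the smallest label within distance $2R$. This has positive probability in $X$, since all $p_t>0$.

The balls around distinct centres are disjoint. Placing a copy of $v$ in each defines a nonzero local function $f$, as in [JT, §3]. Outside $o_{\mathbb P}(N)$ ports, $f_N$ and $P(A,S)f_N$ are disjoint sums of copies of $v$ and $P_{\mathsf G}v$. By (4), $\|\mathbf Pf\|/\|f\|=\|P_{\mathsf G}v\|/\|v\|$. This proves (5) for trees.

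If $\mathsf G$ has one cycle, its universal cover $\mathsf T$ has deck group $\mathbb Z$. Lift a finitely supported $v$ to $L$ consecutive fundamental domains. The lift $v_L$ satisfies $\|v_L\|^2=L\|v\|^2$ and $\|P_{\mathsf T}v_L\|^2=L\|P_{\mathsf G}v\|^2+O(1)$. So (5) holds here too.

Now take a polynomial $q$ within $\varepsilon$ of $h$ on an interval containing all the spectra. Then $\|q(\mathbf H)\|\le\varepsilon$. The vector $q(H)e$ is determined by a ball of fixed radius. If that ball has at most one cycle, attaching branches extends it to a network covered by (5). Thus (L1) gives $\max_e\|h(H)e\|\le2\varepsilon$ with probability tending to one. ∎

## 3. An inequality for symmetric groups

Let $W=\bigsqcup_aW_a$ be finite, and let $\mathfrak G=\prod_a\operatorname{Sym}(W_a)$ act unitarily on a finite-dimensional Hilbert space. For a vector $F$, set
$$\mathcal E(F)=\sum_a\frac1{|W_a|}\sum_{\{x,y\}\subset W_a}\|(x\,y)F-F\|^2.$$
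For $B\subset W$, let $\Pi_B$ be the projection onto the vectors fixed by $\mathfrak G_B=\prod_a\operatorname{Sym}(W_a\cap B)$.

**Lemma 8.**

- **(a)** *$\|F-\Pi_WF\|^2\le\mathcal E(F)$.*
- **(b)** *Suppose each point is left out of $B$ independently with probability $\beta\in(0,1)$. Then for $F\ne0$,*
$$\mathbb E\|\Pi_BF\|^2\ge\|F\|^2\,\beta^{\mathcal E(F)/\|F\|^2}.$$

*Proof.* An irreducible representation of $\mathfrak G$ is given by partitions $\lambda^a\vdash|W_a|$. Define its *level* to be $l=\sum_a(|W_a|-\lambda^a_1)$. Let $F_l$ be the component of $F$ of level $l$.

In the representation $\lambda\vdash n$, the sum of all transpositions acts as the sum of the contents of $\lambda$ (see [DS]). That sum is at most $\sum_i\binom{\lambda_i}2\le n(\lambda_1-1)/2$. It follows that
$$\mathcal E(F)\ge\sum_ll\,\|F_l\|^2,$$
which proves (a).

The operator $\mathbb E\Pi_B$ comes from a central element of the group algebra, so it is scalar on each irreducible representation. By the branching rule, an irreducible representation of level $l$ has a nonzero vector fixed by $\mathfrak G_{W\setminus I}$ for some $I$ with $|I|=l$. Testing on this vector shows that the scalar is at least $\mathbb P(B\cap I=\emptyset)=\beta^l$. Thus $\mathbb E\|\Pi_BF\|^2\ge\sum_l\beta^l\|F_l\|^2$, and Jensen's inequality gives (b). ∎

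We apply the lemma to functions of a matching that is uniform on an orbit of $\mathfrak G$, where $\mathfrak G$ acts by conjugation. Write
$$\sigma^{xy}=(x\,y)\,\sigma\,(x\,y)$$
for a *switching*. It changes $S$ only on the ports $x,\sigma x,y,\sigma y$. By (a), a function that changes by at most $L$ under each switching has variance at most $|W|L^2$.

## 4. The doubling inequality

Let $V$ be $\alpha$-balanced. Let $H_0$ be any Hermitian matrix on $\mathbb C^k\otimes\mathbb C^V$, let $b$ be Hermitian, and suppose $\|H_0\|+\|b\|\le M$. Let $S^{(m)}$ be a uniform matching of the disjoint union of $m$ copies of $V$. Define
$$t_m(h)=\mathbb E\operatorname{Tr}h\big(H_0^{\oplus m}+b\otimes S^{(m)}\big),\qquad D_m(h)=2t_m(h)-t_{2m}(h).$$

**Proposition 9.** *There are $C$ and $\kappa$, depending only on $k,M,\alpha$, such that for all $m$ and all smooth $h$,*
$$|D_m(h)|\le C\|h\|_{C^\kappa[-M-1,M+1]}.$$

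*Proof.* Replacing $V$ by $m$ copies, we may take $m=1$. We may also assume that $N=|V|$ is large, since otherwise the bound is trivial.

For a matching $\sigma$ of $V\times\{1,2\}$, put $H_\sigma=H_0^{\oplus2}+b\otimes S$. Fix $z$ with $|\operatorname{Re}z|\le M+1$ and $0<\eta:=|\operatorname{Im}z|\le1$. Set
$$\psi(\sigma)=\log|\det(H_\sigma-z)|,\qquad G=(H_\sigma-z)^{-1}.$$
We first compare the expectations of $\psi$ in the two models.

**Step 1: the interpolation.** Let $\mathfrak G=\prod_{c,i}\operatorname{Sym}(V_c\times\{i\})$. Let $I_c^i$ be the set of ports of colour $c$ in copy $i$ whose partner lies in the same copy. Counting pairs within and across the copies gives
$$|I_c^1|=|I_{\bar c}^1|=|I_c^2|=:w_c.$$
The vector $w=(w_c)$ determines the $\mathfrak G$-orbit of $\sigma$. Let $\mathbb E_w$ denote the uniform average over this orbit. It is invariant under exchanging the two copies. The orbit with $w_c=|V_c|$ for all $c$ is the model of two independent matchings.

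Fix a colour $c$, write $I^i=I^i_c$, and assume $w_c\ge|V_c|/4$. Choose $\sigma$ uniformly in the orbit $w$. Then choose $x\in I^1$ and $y\in I^i$ independently and uniformly. The law of $\sigma^{xy}$ is $\mathfrak G$-invariant. Therefore:

- If $i=1$, then $\sigma^{xy}$ is uniform on the orbit $w$.
- If $i=2$, then $\sigma^{xy}$ is uniform on a neighbouring orbit $w'$. When $c\ne\bar c$, both $w_c$ and $w_{\bar c}$ drop by one. When $c=\bar c$, $w_c$ drops by two.

We show that these two moves change $\mathbb E\psi$ by nearly the same amount.

**Step 2: the increment as a smooth function.** Let $G[x,y]$ be the $4k\times4k$ submatrix of $G$ indexed by $(x,\sigma x,y,\sigma y)$. For $y\notin\{x,\sigma x\}$,
$$\psi(\sigma^{xy})-\psi(\sigma)=\log|\det(1+\Delta G[x,y])|.$$
Here $\Delta$ is one fixed matrix, with $\|\Delta\|\le2M$. The determinant has modulus at most $(1+2M/\eta)^{4k}$. Reversing the switching gives the same bound for its reciprocal.

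Put $\vartheta=(1+2M/\eta)^{-8k}$. Fix a smooth function $\varphi$ on $\mathbb R$ that equals $\log$ on $[1,\infty)$. Fix a smooth compactly supported $\chi$ on $M_{4k}(\mathbb C)$ that equals $1$ on the operator-norm unit ball. Define
$$\Phi(T)=\tfrac12\chi(\eta T)\Big(\log\vartheta+\varphi\big(|\det(1+\Delta T)|^2/\vartheta\big)\Big).$$
Then the increment equals $\Phi(G[x,y])$. The support of $\Phi$ has radius at most $C/\eta$, and its derivatives up to any fixed order are at most $C\eta^{-C}$. Fourier inversion on the real vector space $M_{4k}(\mathbb C)$ therefore gives
$$\Phi(T)=\int e^{\mathrm i\langle\xi,T\rangle}\widehat\Phi(\xi)\,d\xi,\qquad\int(1+|\xi|)^2|\widehat\Phi(\xi)|\,d\xi\le C\eta^{-C}.\tag{6}$$

Let
$$J_i=\mathbb E_w\frac1{w_c^2}\sum_{x\in I^1,\,y\in I^i}\Phi(G[x,y]).$$
The pairs with $y\in\{x,\sigma x\}$ occur only for $i=1$ and have total weight at most $2/w_c$. So Step 1 gives
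$$J_2=\mathbb E_{w'}\psi-\mathbb E_w\psi,\qquad|J_1|\le C\eta^{-C}/N.\tag{7}$$

**Step 3: factorization.** Fix $\xi$ and put $L=1+|\xi|/\eta$. Write
$$e^{\mathrm i\langle\xi,G[x,y]\rangle}=u_xv_ye^{\mathrm i\phi_{xy}}.$$
Here $u_x$ and $v_y$ have modulus one and come from the diagonal blocks at $(x,\sigma x)$ and $(y,\sigma y)$. The real number $\phi_{xy}$ comes from the off-diagonal blocks.

The matrix $(\phi_{xy})$ is a linear combination of boundedly many submatrices of $G$, their transposes and their complex conjugates. The coefficients are at most $|\xi|$ in modulus. Hence $\|\phi\|\le CL$ and $\|\phi\|_2^2\le CL^2w_c$. Since $|e^{\mathrm is}-1-\mathrm is|\le s^2/2$, we obtain
$$\frac1{w_c^2}\sum_{x\in I^1,\,y\in I^i}u_xv_ye^{\mathrm i\phi_{xy}}=u^{(1)}v^{(i)}+O(L^2/N).\tag{8}$$
Here $u^{(1)}$ and $v^{(i)}$ are the averages of $u$ over $I^1$ and of $v$ over $I^i$.

A switching by a transposition in $\mathfrak G$ changes at most four ordered pairs $(x,\sigma x)$. It changes $G$ by a matrix of rank at most $4k$ and norm at most $2/\eta$. The sum of the trace norms of disjoint diagonal blocks is at most the trace norm of the whole matrix. So each of these averages changes by at most $CL/N$. By Lemma 8(a), each has variance at most $CL^2/N$.

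Exchanging the copies shows that $\mathbb E_wv^{(1)}=\mathbb E_wv^{(2)}$. By Cauchy–Schwarz,
$$\big|\mathbb E_w[u^{(1)}(v^{(2)}-v^{(1)})]\big|=\big|\mathbb E_w[(u^{(1)}-\mathbb E_wu^{(1)})(v^{(2)}-v^{(1)})]\big|\le CL^2/N.$$
Combining this with (6), (7) and (8) yields
$$|\mathbb E_{w'}\psi-\mathbb E_w\psi|\le C\eta^{-C}/N.\tag{9}$$

**Step 4: summing the increments.** Every orbit with all $w_c\ge|V_c|/4$ is reached from the independent model in at most $N$ steps covered by (9).

For a uniform matching of the doubled set, $\mathbb Ew_c\ge|V_c|/3$. Lemma 8(a), applied to the full colour-preserving group, gives $\operatorname{Var}w_c\le CN$. So the remaining orbits have total probability $O(1/N)$. Since $|\psi|\le CN/\eta$, we conclude that
$$\big|D_1(\log|\cdot-z|)\big|\le C\eta^{-C_0}\tag{10}$$
for some integer $C_0\ge1$.

**Step 5: smooth functions.** Using a fixed cutoff, we may assume that $h$ is supported in $(-M-1,M+1)$. Put $\kappa=C_0+3$. Let $\chi_0$ be smooth, supported in $[-1,1]$ and equal to $1$ near $0$. Define
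$$\tilde h(s+\mathrm iy)=\chi_0(y)\sum_{j=0}^{\kappa-2}h^{(j)}(s)\frac{(\mathrm iy)^j}{j!}.$$
The Laplacian of the sum telescopes, so $|\nabla^2\tilde h|\le C\|h\|_{C^\kappa}|y|^{C_0}$. Moreover,
$$h(\lambda)=\frac1{2\pi}\int_{\mathbb C}\nabla^2\tilde h(z)\log|\lambda-z|\,d^2z.$$
Integrating (10) against $|\nabla^2\tilde h|$ completes the proof. ∎

We will use the proposition through the telescoping identity
$$t_1(h)=\sum_{j\ge0}2^{-j-1}D_{2^j}(h),\qquad\text{valid whenever }t_m(h)/m\to0.\tag{11}$$

## 5. Noise stability and the proof of Theorem 4

By Lemma 6 and (4), Theorem 4 follows from the next proposition.

**Proposition 10.** *In a cell model, $\mathbb E\operatorname{Tr}h(H)\to0$ for every pencil and every test function $h$.*

*Proof.* Put $F=h(H)$, so that $0\le F\le1$. Let $\gamma_N=\mathbb E\|F\|_2^2$. There is a test function $h_1$ equal to $1$ on $\operatorname{supp}h$, and $h\le h_1^2$. So it suffices to prove $\gamma_N\to0$ for every test function. Constants may depend on $h$, the pencil and the model, but not on $N$.

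**Step 1: there are boundedly many outliers.** Fix one collection of cells in the sequence. Apply Section 4 to $m$ copies of it. As $m\to\infty$, these networks satisfy (L1), so Lemma 7(b) gives $t_m(h_1)/m\to0$. Proposition 9 and (11) give $t_1(h_1)\le C$.

Let $\Theta$ be the spectral projection of $H$ onto $\operatorname{supp}h$. We have shown that
$$\mathbb E\operatorname{Tr}\Theta\le C.\tag{12}$$

**Step 2: stability under switching.** Let $\mathfrak G=\prod_c\operatorname{Sym}(V_c)$. It acts on matrix-valued functions of $\sigma$ through the argument only. We give these functions the norm $(\mathbb E\|\cdot\|_2^2)^{1/2}$.

Use primes for quantities evaluated at $\sigma^{xy}$, and dots for derivatives of $h$. Put
$$\Delta=H'-H,\qquad \Gamma_{xy}^2=\|\Delta\Theta\|_2^2+\|\Delta\Theta'\|_2^2.$$
Let $(\lambda_i,v_i)$ and $(\lambda_j',v_j')$ be orthonormal eigensystems of $H$ and $H'$. Then
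$$\langle v_j',\Delta v_i\rangle=(\lambda_j'-\lambda_i)\langle v_j',v_i\rangle.$$
In the next two sums, a term vanishes unless $\lambda_i$ or $\lambda_j'$ lies in $\operatorname{supp}h$. Hence
$$\|F'-F\|_2^2=\sum_{i,j}|h(\lambda_j')-h(\lambda_i)|^2|\langle v_j',v_i\rangle|^2\le C\Gamma_{xy}^2$$
and
$$\big|\operatorname{Tr}(F'-F-\dot h(H)\Delta)\big|\le\sum_{i,j}\big|h(\lambda_j')-h(\lambda_i)-\dot h(\lambda_i)(\lambda_j'-\lambda_i)\big|\,|\langle v_j',v_i\rangle|^2\le C\Gamma_{xy}^2.$$
Since $\Delta$ has bounded rank and norm, we have $\Gamma_{xy}\le C$ and $|\operatorname{Tr}\dot h(H)\Delta|\le C\|\Delta\Theta\|_2$. It follows that $|\operatorname{Tr}F'-\operatorname{Tr}F|\le C\Gamma_{xy}$.

Let $\Theta_{uu}$ be the $k\times k$ diagonal block of $\Theta$ at port $u$. Then
$$\|\Delta\Theta\|_2^2\le C\sum_{u\in\{x,\sigma x,y,\sigma y\}}\operatorname{Tr}\Theta_{uu}.$$
The pair $(\sigma,\sigma^{xy})$ is exchangeable, so the two terms of $\Gamma_{xy}^2$ have equal expectations. Summing over switchings and using (12),
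$$\sum_c\frac1{|V_c|}\sum_{\{x,y\}\subset V_c}\mathbb E\,\Gamma_{xy}^2\le C\,\mathbb E\operatorname{Tr}\Theta\le C.$$
Thus $\mathcal E(F)\le C$ and $\mathcal E(\operatorname{Tr}F)\le C$. By Lemma 8(a) and (12),
$$\mathbb E(\operatorname{Tr}F)^2\le C.\tag{13}$$

**Step 3: conditioning on a subcritical set of edges.** Let $d=\max_t|V^t|$ and $\beta=(2d)^{-1/2}$. Let $B$ be the set of ports whose label exceeds $\beta$. Call an edge *open* if neither of its ports lies in $B$. Let $\sigma_B$ be the set of open edges, and put
$$K=\mathbb E[F\mid B,\sigma_B].$$

For fixed $B$, the fibres of $\sigma\mapsto\sigma_B$ are exactly the orbits of $\mathfrak G_B$. Indeed, consider two matchings with the same open edges. Every other port outside $B$ has a partner in $B$ under each matching, and we map the first partner to the second. The remaining ports of $B$ carry matchings with equal colour counts, and these are conjugate.

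So $K=\Pi_BF$, and Lemma 8(b) gives
$$\mathbb E\operatorname{Tr}(FK)=\mathbb E\|K\|_2^2\ge\gamma_N\,\beta^{C/\gamma_N}\qquad(\gamma_N>0).\tag{14}$$
Also $0\le K\le1$. By Jensen's inequality, $\mathbb E\|K\|_2^2\le\gamma_N\le C$ and $\mathbb E(\operatorname{Tr}K)^2\le C$.

Suppose $g$ is a permutation of the cells that preserves types, $B$ and $\sigma_B$. Then $gF(\sigma)g^{-1}=F(g\sigma g^{-1})$, and conjugation by $g$ preserves the fibre. Therefore $K$ commutes with $g$.

**Step 4: the correlation tends to zero.** A *cluster* is a connected component of the graph of open edges. Its *shape* is its isomorphism class, recording types, port names, open edges and which ports lie in $B$.

Fix $L$. There are finitely many tree shapes $s$ with at most $L$ cells. Each has positive probability in $X$, because the partners of its remaining ports may all lie in $B$. By (L2), the number $m_s$ of clusters of shape $s$ satisfies $m_s/N\to c_s>0$ in probability.

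Identify each such cluster with a fixed model of its shape. If there are several identifications, choose the one with the lexicographically smallest list of labels. This is a local rule. The vectors supported on the clusters of shape $s$ then form a space $\mathbb C^{m_s}\otimes\mathcal H_s$, where $\dim\mathcal H_s$ does not depend on $N$.

Write $1=Q_1+Q_2+Q_3+Q_4$, where the $Q_j$ are the orthogonal projections onto:

1. vectors supported on clusters with more than $L$ cells;
2. vectors supported on clusters with at most $L$ cells that contain a cycle;
3. $\bigoplus_s\mathbf 1\otimes\mathcal H_s$;
4. $\bigoplus_s\mathbf 1^\perp\otimes\mathcal H_s$.

We bound $\mathbb E\operatorname{Tr}(FQ_jK)$ for each $j$.

*Large clusters.* Given $\sigma$, the cluster of any cell has expected size at most $\sum_j(d\beta^2)^j=2$. The labels are independent of $\sigma$, so Markov's inequality gives $\mathbb E\|FQ_1\|_2^2\le2\gamma_N/L$. Hence
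$$|\mathbb E\operatorname{Tr}(FQ_1K)|\le C/\sqrt L,$$
with $C$ independent of $L$.

*Small clusters with a cycle.* By (L1), the rank of $Q_2$ is bounded in probability. Lemma 7(b) gives $\|FQ_2\|\to0$ in probability.

*Invariant vectors.* The range of $Q_3$ has an orthonormal basis of boundedly many vectors $m_s^{-1/2}\mathbf 1\otimes e$. Outside $o_{\mathbb P}(N)$ ports, each $\mathbf 1\otimes e$ agrees with $f_N$ for a local function $f$. Lemma 7(a) gives $\|FQ_3\|\to0$ in probability.

*The remaining vectors.* The matrix $K$ commutes with $\prod_s\operatorname{Sym}(m_s)$, which permutes clusters of equal shape. By Schur's lemma, $K$ preserves each $\mathbf 1^\perp\otimes\mathcal H_s$, and each of its eigenvalues there has multiplicity at least $m_s-1$. Since $K\ge0$,
$$\|Q_4K\|\le\frac{\operatorname{Tr}K}{\min_sm_s-1}\to0\quad\text{in probability}.$$

Combining the last three cases,
$$|\operatorname{Tr}(F(1-Q_1)K)|\le(\|FQ_2\|+\|FQ_3\|)\operatorname{Tr}K+\|Q_4K\|\operatorname{Tr}F.$$
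The three operator norms are at most $1$ and tend to zero in probability. Both traces are bounded in $L^2$ by (13). So the expectation of the right side tends to zero.

Thus $\limsup\mathbb E\operatorname{Tr}(FK)\le C/\sqrt L$ for every $L$. By (14), $\gamma_N\to0$. ∎

## 6. Proof of Theorem 5

We transfer Proposition 10 from many copies of $V$ to a single copy. The reason this works is that the first two terms in the expansion of a fixed moment do not depend on the number of copies.

**Lemma 11.** *In the setting of Theorem 5, let $P$ be a fixed polynomial. For large $N$ and all $m\ge1$,*
$$\mathbb E\operatorname{Tr}P(A^{\oplus m},S^{(m)})=m\mu_0+\mu_1+O(1/N).$$
*Here $\mu_0$ and $\mu_1$ may depend on $(V,A)$ but not on $m$, and $\mu_1=O(1)$. The implied constants depend only on $P,M,\alpha$.*

*Proof.* Monomials without $S$ are trivial. So consider $\operatorname{Tr}(B_1S\cdots B_qS)$, where each $B_i$ is a direct sum of $m$ equal blocks with bounded absolute row and column sums. It equals
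$$\sum_{x_1,\dots,x_{2q}}\ \prod_{i=1}^q B_i(x_{2i-1},x_{2i})\,\mathbf 1\{\sigma x_{2i}=x_{2i+1}\},\qquad x_{2q+1}=x_1.$$
Group the terms by the colours of the $x_j$ and by the partition $\mathcal P$ of $\{1,\dots,2q\}$ that records their coincidences. A group contributes only if the pairs $\{2i,2i+1\}$ induce a matching of the blocks of $\mathcal P$, with $e$ pairs say.

The probability that these $e$ pairs are present is a product of $e$ factors $(m|V_c|-j)^{-1}$, with $0\le j\le2q$. It therefore equals
$$(mN)^{-e}\big(c_0+c_1(mN)^{-1}+O((mN)^{-2})\big),$$
where $c_0,c_1$ are bounded and independent of $m$.

By Möbius inversion, the sum of $\prod_iB_i$ over the group is a fixed linear combination of sums indexed by coarsenings $\mathcal P'$ of $\mathcal P$. In the sum for $\mathcal P'$, the $x_j$ have the prescribed colours and are constant on blocks, with no distinctness condition.

That sum factors over the components of the graph on $\mathcal P'$ with edges $\{2i-1,2i\}$. All indices in one component must lie in one copy of $V$. Summing along a spanning tree shows that the component contributes $mN$ times a bounded number that is independent of $m$.

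There are at most $e+1$ components, because adding the $e$ matching edges makes the graph connected. Collecting powers of $mN$ proves the lemma. ∎

*Proof of Theorem 5.* Fix a pencil and the function $h$ from Lemma 6. Consider any $(V,A)$ for which $h$ is a test function.

With $V$ fixed and $m\to\infty$, the $m$ copies of $V$ form a cell model with one type. Proposition 10 gives $t_m(h)\to0$. Hence $D_m(h)\to0$ as $m\to\infty$.

Let $q$ be a polynomial in one variable. Lemma 11 gives $|D_m(q)-D_{m'}(q)|\le C_q/N$ for all $m,m'$. Proposition 9 then gives
$$|D_m(h)-D_{m'}(h)|\le2C\|h-q\|_{C^\kappa}+C_q/N.$$
Let $m'\to\infty$ and apply (11). We obtain
$$\mathbb E\operatorname{Tr}h(H)=t_1(h)\le2C\|h-q\|_{C^\kappa}+C_q/N.$$
The constants do not depend on $(V,A)$. Let $N\to\infty$, and then let $q\to h$ in $C^\kappa$. Lemma 6 and Markov's inequality finish the proof. ∎

## 7. The limit operator and Theorem 1

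The Bernoulli graphing of a regular tree is Ramanujan [BSV]. For a random tree, functions of the tree itself must also be controlled. We do this by recording the direction in which a function looks deepest.

Let $L^2_0(X)$ be the space of functions with mean zero on each piece $Y_c\times Y_{\bar c}$. It is invariant under $\mathbf S$.

**Lemma 12.** *For each type $t$ there are mutually orthogonal projections $(\Lambda_x)_{x\in V^t}$ on $L^2(\Omega_t)$, each annihilating the constants, such that $\Lambda=\bigoplus_t\sum_xE_{xx}\otimes\Lambda_x$ satisfies*
$$(1-\Lambda)\,\mathbf S\,(1-\Lambda)=0\quad\text{on }L^2_0(X).$$

*Proof.* In each $L^2(Y_c)$, let $\mathcal L_j$ be the space of functions of the first $j$ generations of the branch. Thus $\mathcal L_0$ consists of the constants, and $\mathcal L_1$ consists of functions of the first pair $(t,x)$ and its labels. Put $\mathcal D_0=\mathcal L_0$ and $\mathcal D_j=\mathcal L_j\ominus\mathcal L_{j-1}$.

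By (2), $L^2_0(X)$ is the orthogonal sum, over the colours and over $(i,j)\ne(0,0)$, of the spaces $\mathcal D_i\otimes\mathcal D_j$. Let $\Lambda$ project onto the summands with $i\le j$. The operator $\mathbf S$ exchanges $i$ and $j$, which gives the displayed identity.

The range of $\Lambda$ is the sum of the spaces $\mathcal L_j\otimes\mathcal D_j$ with $j\ge1$. Now use the coordinates (3), and write $y_x$ for the branch attached to port $x$. On $\{x\}\times\Omega_t$, this range is
$$\bigoplus_{j\ge1}L^2([0,1]^{V^t})\otimes\mathcal D_j(y_x)\otimes\bigotimes_{x'\ne x}\mathcal L_{j-1}(y_{x'}).$$
Let $\Lambda_x$ project onto this space. On its range, the branch at $x$ has strictly greater depth than every other branch. So these spaces are mutually orthogonal. ∎

The lemma gives a useful inequality. On $L^2_0(X)$, the projections $1-\Lambda$ and $\mathbf S(1-\Lambda)\mathbf S$ are orthogonal. The operator $\mathbf S$ exchanges their ranges and preserves the complement of their sum. Decompose $g\in L^2_0(X)$ accordingly as $g_1+g_2+g_3$, so that $\Lambda g=g_2+g_3$. For $0<\theta\le1$,
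$$|\langle g,\mathbf Sg\rangle|\le2\|g_1\|\|g_2\|+\|g_3\|^2\le\theta\|g\|^2+(\theta^{-1}-\theta)\|\Lambda g\|^2.\tag{15}$$

*Proof of Theorem 1.* Let $V$ be the set of half-edges, with one colour. Let $v(x)$ be the vertex of the half-edge $x$. Define three matrices on $\mathbb C^V$:

- $Q$ averages over the half-edges at each vertex;
- $J$ averages over all half-edges;
- $R=\operatorname{diag}(1/d_{v(x)})$.

For every degree sequence, their absolute row and column sums are at most $1$. Also $Q-J$ is a projection. Put
$$T_\pm=(Q-J)\big(\theta+(\theta^{-1}-\theta)R\pm S\big)(Q-J).$$

Consider the limit operators for the single type $V$. A vector $g=(g_x)_{x\in V}$ in the range of $\mathbf Q-\mathbf J$ has mean zero, and $g_x\in L^2(\Omega)$ depends only on $v(x)$. Write $g_x=g_{v(x)}$. Since the $\Lambda_x$ are mutually orthogonal,
$$\|\Lambda g\|^2=\frac1N\sum_v\sum_{x:v(x)=v}\|\Lambda_xg_v\|^2\le\frac1N\sum_v\|g_v\|^2=\langle g,\mathbf Rg\rangle.$$
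By (15), $0\le\mathbf T_\pm\le C:=1+\theta^{-1}$. Apply Theorem 5 to the polynomials $C-T_\pm$. It gives $T_\pm\ge-\varepsilon$ with probability tending to one, uniformly in the degrees.

Given $f$ with $\sum_v d_vf_v=0$, put $\tilde f_x=f_{v(x)}$. Then $\tilde f$ lies in the range of $Q-J$, and
$$\langle\tilde f,S\tilde f\rangle=\langle f,\mathsf Af\rangle,\qquad\|\tilde f\|^2=\sum_vd_v|f_v|^2,\qquad\langle\tilde f,R\tilde f\rangle=\sum_v|f_v|^2.$$
This proves (1).

If all $d_v\ge\delta$, take $\theta=(\delta-1)^{-1/2}$. Then
$$\frac{\theta(d_v-1)+\theta^{-1}}{d_v}\le\theta+\frac{\theta^{-1}-\theta}{\delta}=\rho_\delta,$$
which gives the eigenvalue bound.

For the lower bound, fix a radius. Repeatedly choose an unseen vertex of degree $\delta$ and explore its neighbourhood to that radius. Abandon the attempt on meeting a previously seen vertex or a vertex of another degree.

Each attempt exposes $O(1)$ edges, and there are $\Omega(N)$ vertices of degree $\delta$. So each of the first $\lfloor\log N\rfloor$ attempts succeeds with conditional probability bounded below. With probability tending to one, two attempts succeed.

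Their interiors are disjoint, nonadjacent copies of a ball in the $\delta$-regular tree. The extreme normalized eigenvalues of this ball tend to $\pm\rho_\delta$ as the radius grows. Cauchy interlacing completes the proof. ∎

**Remark.** The same computation applies when the cells are single vertices. Consider a bounded-degree unimodular Galton–Watson tree of minimum degree $\delta\ge2$. The Markov operator of its Bernoulli graphing then has norm at most $\rho_\delta$ on mean-zero functions. The tree contains arbitrarily large $\delta$-regular balls, so its spectral radius is at least $\rho_\delta$. Hence the graphing is Ramanujan, which answers [JT, Question 6.2].

## 8. Proofs of Theorem 2 and Corollary 3

We combine Lemma 12 with the Khintchine decomposition of Ricard and Xu [RX]. Pisier [P] used that decomposition in a similar way for strong convergence of free products. We cite one result from [RX]: in a reduced free product, the projection onto the span of the reduced words of length $d$ has norm at most $C(d+1)$.

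**Notation.** Let $\mathcal A_i$ be the unital $*$-algebra generated by $z_i$. Choose an orthonormal linear basis $(e_s)_{s\in I_i}$ of its trace-zero part, and represent each $e_s$ by a fixed polynomial. For kinds 2 and 3, use the nontrivial powers of the generator.

A word $\mathbf s=s_1\cdots s_d$ is *reduced* if consecutive letters belong to different families. The products $e_{\mathbf s}=e_{s_1}\cdots e_{s_d}$ over reduced words form an orthonormal linear basis of the algebraic free product.

Define a linear map $\zeta_n$ by
$$\zeta_n(e_{\mathbf s})=e_{s_1}(Z)\cdots e_{s_d}(Z)|_{\mathbf 1^\perp}.$$
By (H2), each polynomial relation of $z_i$ holds for $Z_i|_{\mathbf 1^\perp}$ up to $o(1)$ in norm. So for every $P$,
$$\|P(Z)|_{\mathbf 1^\perp}-\zeta_n(P(z))\|\to0.\tag{16}$$

**Step 1: the comparison model.** Give each family of kind 1 or 2 its own pair of colours $c\ne\bar c$. Give each family of kind 3 its own colour $c=\bar c$. On $V=\mathcal C\times[n]$, a uniform matching has the form
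$$S=\sum_cE_{c\bar c}\otimes U_c,\qquad U_{\bar c}=U_c^*.$$
It supplies all the required independent permutations and matchings. Each $1\otimes U_c$ is a polynomial in $S$ and the matrices $E_{cc'}\otimes1$.

For the single type $V$, we likewise have $\mathbf S=\sum_cE_{c\bar c}\otimes\mathbf U_c$. The $\mathbf U_c$ are unitaries on $\mathbb C^n\otimes L^2(\Omega)$ that fix the constants. Let $\mathcal H_0$ be the mean-zero subspace, and let $J$ be the projection of $\mathbb C^n$ onto $\mathbb C\mathbf 1$.

Define operators on $\mathcal H_0$ by
$$\pi_n(e_s)=\begin{cases}\mathbf U_c\big(e_s(A)(1-J)\otimes1\big)\mathbf U_c^*&\text{for kind 1},\\ e_s(\mathbf U_c)&\text{for kinds 2 and 3}.\end{cases}$$
Extend $\pi_n$ multiplicatively to reduced words, and then linearly.

With $U_c$ in place of $\mathbf U_c$, the same expressions agree with $\zeta_n$ on $\mathbf 1^\perp$. Multiply them on both sides by $1-J$, and note that the range of $(1-J)\otimes1$ lies in $\mathcal H_0$. By (H1), Theorem 5 applies. For each fixed $x$ it gives
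$$\|\zeta_n(x)\|\le\|\pi_n(x)\|+o_{\mathbb P}(1).\tag{17}$$

**Step 2: orthogonality relations.** Put $\Lambda_c=\sum_{v\in[n]}E_{vv}\otimes\Lambda_{(c,v)}$. By Lemma 12, these are mutually orthogonal projections. On $\mathcal H_0$, the unitary $\mathbf U_c$ maps the range of $1-\Lambda_{\bar c}$ into the range of $\Lambda_c$. Also, for every $n\times n$ matrix $B$,
$$\Lambda_c(B\otimes1)\Lambda_c=\sum_vB_{vv}E_{vv}\otimes\Lambda_{(c,v)}.\tag{18}$$

For family $i$, with colour $c$, set $p_i=\Lambda_c$ in kinds 1 and 3, and $p_i=\Lambda_c+\Lambda_{\bar c}$ in kind 2. The $p_i$ are mutually orthogonal. Put $q_i=1-p_i$. For $s,t\in I_i$ we claim that
$$\begin{aligned}q_i\pi_n(e_s)q_i&=o(1),\\ q_i\pi_n(e_s)^*\pi_n(e_t)q_i&=\delta_{st}q_i+o(1),\\ q_i\pi_n(e_s)\pi_n(e_t)^*q_i&=\delta_{st}q_i+o(1).\end{aligned}\tag{19}$$

In kinds 2 and 3 these hold exactly, because each nontrivial power of the generator maps the range of $q_i$ into that of $p_i$. In kind 1, we have $\mathbf U_c^*q_i=\Lambda_{\bar c}\mathbf U_c^*q_i$. So (19) follows from (18) and the diagonal condition in (H2). The factor $1-J$ changes the relevant diagonal entries by only $O(1/n)$.

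**Step 3: words of fixed length.** Let $x=\sum_{|\mathbf s|=d}x_{\mathbf s}e_{\mathbf s}$ be a finite sum, with $x_{\mathbf s}=0$ for non-reduced words. We use only the finitely many letters that occur in $x$. For $s\in I_i$, put
$$L_s=p_i\pi_n(e_s)q_i,\qquad N_s=p_i\pi_n(e_s)p_i,\qquad R_s=q_i\pi_n(e_s)p_i.$$
By (19), $\pi_n(e_s)=L_s+N_s+R_s+o(1)$. Also by (19), the row $(L_s)_s$ and the column $(R_s)_s$ have norm at most $1+o(1)$. By iteration, the same holds for the row of products $L_{\mathbf s}$ and the column of products $R_{\mathbf s}$ of any fixed length.

Expand a reduced word in these operators. Since $p_ip_j=0$ for $i\ne j$, a factor $N$ or $R$ can only be followed by a factor $R$. Therefore
$$\pi_n(x)=\sum_{j=0}^d\ \sum_{\substack{|\mathbf s|=j\\|\mathbf t|=d-j}}x_{\mathbf s\mathbf t}L_{\mathbf s}R_{\mathbf t}+\sum_{j=1}^d\sum_{i=1}^r\ \sum_{\substack{|\mathbf s|=j-1\\|\mathbf t|=d-j}}L_{\mathbf s}\,p_i\pi_n(x^i_{\mathbf s,\mathbf t})p_i\,R_{\mathbf t}+o(1),$$
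where $x^i_{\mathbf s,\mathbf t}=\sum_{u\in I_i}x_{\mathbf su\mathbf t}e_u\in\mathcal A_i$.

Up to $o(1)$, each innermost sum has norm at most that of its coefficient matrix, $(x_{\mathbf s\mathbf t})$ or $(x^i_{\mathbf s,\mathbf t})$. For kinds 2 and 3, this uses the spectral theorem. For kind 1, it uses (H2) with matrix coefficients. That extension is automatic: (H2) defines an injective $*$-homomorphism into $\prod_nM_{n-1}/\bigoplus_nM_{n-1}$, and such a map is completely isometric.

Both coefficient matrices have norm at most $\|x\|$. To see this, recall that $x$ is orthogonal to all words of length less than $d$. By traciality,
$$x_{\mathbf s\mathbf t}=\tau(e_{\mathbf s}^*\,x\,e_{\mathbf t}^*),\qquad\tau(y^*x^i_{\mathbf s,\mathbf t}y')=\tau\big((e_{\mathbf s}y)^*\,x\,e_{\mathbf t}^*y'\big)\quad(y,y'\in\mathcal A_i).$$
In the second identity, $\mathbf s$ does not end in $I_i$ and $\mathbf t$ does not begin in $I_i$; all other entries are zero. The maps $(y_{\mathbf s})\mapsto\sum e_{\mathbf s}y_{\mathbf s}$ and $(y_{\mathbf t})\mapsto\sum e_{\mathbf t}^*y_{\mathbf t}$ are isometries into $L^2(\mathcal A,\tau)$. So both matrices are compressions of left multiplication by $x$.

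Together with (17), this gives
$$\|\zeta_n(x)\|\le(r+1)(d+1)\|x\|+o_{\mathbb P}(1).$$

**Step 4: the upper bound.** Suppose $x$ is a combination of words of length at most $d$. The projection bound of [RX] now gives
$$\|\zeta_n(x)\|\le C(d+1)^3\|x\|+o_{\mathbb P}(1).$$
Apply this to $x=(P^*P)^m(z)$ and use (16). We get
$$\|P(Z)|_{\mathbf 1^\perp}\|^{2m}\le C(2m\deg P+1)^3\|P(z)\|^{2m}+o_{\mathbb P}(1).$$
Taking $2m$-th roots and choosing $m$ large proves the upper bound.

**Step 5: traces and the lower bound.** Consider a nonempty reduced word. In each letter of kind 1, delete the diagonal of $e_s(A)$. By (H2), this changes the word by $o(1)$ in norm.

On a tree network with the single type $V$, the modified word moves along non-backtracking paths of positive length. Indeed, whenever $U_c$ is followed by $U_{\bar c}$, one zero-diagonal matrix lies between them. So all diagonal entries of the word vanish on trees.

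By (L1), the coefficient $\mu_0$ in Lemma 11 is therefore zero. Hence the expected trace of the modified word is $O(1)$. A switching changes this trace by $O(1)$, so its variance is $O(n)$ by Lemma 8(a). Together with (16), this proves $n^{-1}\operatorname{Tr}P(Z)\to\tau(P(z))$ in probability.

The trace $\tau$ is faithful, so $\|P(z)\|=\lim_m\tau((P^*P)^m(z))^{1/2m}$. Restriction to $\mathbf 1^\perp$ changes normalized traces by $O(1/n)$. The lower bound on the norm follows, and Theorem 2 is proved. ∎

*Proof of Corollary 3.* The adjacency matrix of the product is $ASA$. Here $A=A_{\mathsf H}\otimes1_n$, and $S$ is a uniform perfect matching of the $dn$ half-edges.

By vertex-transitivity, every polynomial in $A_{\mathsf H}$ has constant diagonal. So $A$ is homogeneous, with limit $A_{\mathsf H}$ under the normalized trace. The law of $S$ is invariant under conjugation by permutations, so Theorem 2 applies to the pair $(A,S)$. It follows that $\operatorname{spec}(ASA|_{\mathbf 1^\perp})$ converges to $\operatorname{spec}(asa)$, where $a$ and $s$ are the free limits.

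Let $g_1,\dots,g_d$ be the standard generators of $\mathbb Z_2^{*d}$. In $M_d\otimes C_r^*(\mathbb Z_2^{*d})$, with its faithful trace, take
$$a=A_{\mathsf H}\otimes1,\qquad s=\sum_jE_{jj}\otimes\lambda(g_j).$$
These are free: a trace-zero polynomial in $A_{\mathsf H}$ has zero diagonal, so alternating products expand into reduced words in the $g_j$.

The operator $asa$ is the adjacency operator of the zig-zag product of the $d$-regular tree with $\mathsf H$. The maximum of its spectrum is $\Lambda_{\mathsf H}$, by [CCM] and [DM, Appendix A]. ∎
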